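\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bG}{\mathbf G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Hdg}{\operatorname{Hdg}}
\newcommand{\Her}{\operatorname{Her}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\prim}{\mathrm{prim}}

\title[Ball Quotients of the Second Kind]{On the Hodge Conjecture for Ball Quotients of the Second Kind}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
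An arithmetic quotient of the complex $p$-ball is defined by a Hermitian form over a division algebra of some degree $d$ over a CM field. For compact congruence quotients with $d=1$, Bergeron, Millson and Moeglin proved the Hodge conjecture in codimensions at most $p/3$ and at least $2p/3$. We prove it in the same range when $d=2$, along with a corresponding range of the generalized Hodge conjecture. We also prove it for all odd $d$, under a condition on the level at the non-split places. For arbitrary $d$, we show that in the congruence tower the Hodge classes of codimension at most $p/3$ are generated by the canonical class and the Hodge classes of one fixed codimension.
\end{abstract}

\maketitle

\section{\bf Introduction}

Let $E\subset\C$ be a CM field with maximal totally real subfield $F$. Write $\A$ for the adeles of $F$ and $v_0$ for its given real place. Let $D$ be a central division algebra of degree $d$ over $E$, with a positive involution $*$ of the second kind. Let $V$ be a Hermitian space of rank $n$ over $D$, and put
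\[ G=U(V),\qquad N=nd=p+1,\qquad p\ge2. \]
We assume that $V$ has signature $(p,1)$ at $v_0$ and is positive definite at the other real places. We also assume that $V$ is anisotropic, which is automatic if $d\geq 2$. For a neat compact open subgroup $K\subset G(\A_f)$, one then has the smooth projective variety
\[ X_K=G(F)\backslash\big(\mathbb B^p\times G(\A_f)/K\big), \]
where $\mathbb B^p$ is the complex $p$-ball. Every compact arithmetic quotient of $\mathbb B^p$ is commensurable with a component of some $X_K$. It is said to be of the first kind if $d=1$, and of the second kind otherwise.

The Hodge conjecture in codimension $k$ asserts that the space
\[ \Hdg^k(X_K)=H^{2k}(X_K,\Q)\cap H^{k,k}(X_K) \]
is spanned by classes of algebraic cycles. For quotients of the first kind, one has the following result \cite{BMM}.

\begin{Thm}[Bergeron-Millson-Moeglin]\label{T:BMM}
If $d=1$ and $3k\le p$, the Hodge conjecture holds for $X_K$ in codimensions $k$ and $p-k$.
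\end{Thm}

The proof rests on the totally geodesic cycles attached to subspaces of $V$, which for $d=1$ exist in every codimension. For a quotient of the second kind, such cycles exist only in codimensions divisible by $d$. Its Albanese variety is trivial, so one cannot pull back cycles from CM abelian varieties either, for which the Hodge conjecture is now known \cite{O}. Does Theorem \ref{T:BMM} hold nonetheless? Our main theorem says that it does for quaternion algebras.

We say that a Hodge structure has \emph{coniveau} $\geq c$ if all its types $(a,b)$ satisfy $a,b\geq c$.

\begin{Thm}\label{T:main}
Suppose that $d=2$, and let $K$ be any neat level.
\vskip 5pt
\noindent (i) If $3k\le p$, the Hodge conjecture holds for $X_K$ in codimensions $k$ and $p-k$.
\vskip 5pt
\noindent (ii) If $2j-c\le p$, every sub-Hodge structure of $H^j(X_K,\Q)$ of coniveau $\geq c$ is supported on a closed algebraic subset of codimension $c$.
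\end{Thm}

Part (ii) is Grothendieck's generalized Hodge conjecture in the stated range. The first case of (i) not covered by the Lefschetz theorems is that of codimension $2$ on sevenfolds. We deduce (i) from a structure theorem which holds for every $d$. Put
\[ e=\begin{cases} d, &\text{if $d$ is odd;}\\ d/2, &\text{if $d$ is even.}\end{cases} \]

\begin{Thm}\label{T:ring}
Let $d$ be arbitrary and $3k\le p$. For a sufficiently small $K'\subset K$, the pullback to $X_{K'}$ of any class in $\Hdg^k(X_K)$ is a polynomial in the canonical class and in classes of $\Hdg^e(X_{K'})$, with coefficients in $H^0(X_{K'},\Q)$.
\end{Thm}

For $d=2$ one has $e=1$, so the Hodge classes become polynomials in divisor classes. For odd $d$, the generators have the same codimension as the cycles attached to lines in $V$, and we can show that these cycles suffice at many levels.

\begin{Thm}\label{T:odd}
Suppose that $d$ is odd. Assume that $K$ contains a hyperspecial subgroup of $G(F_v)$ for every finite place $v$ not split in $E$, with at most one exception. If $3k\le p$, the Hodge conjecture holds for $X_K$ in codimensions $k$ and $p-k$.
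\end{Thm}

For example, one may take $E=\Q(\sqrt{-7})$ and $n$ odd, with arbitrary level at $7$ and at all split primes.

Here is where the hypothesis on $K$ comes from. The generators in Theorem \ref{T:ring} are theta series attached to auxiliary Hermitian spaces $W$ over $D$, of signature $(e,e)$ at every real place. We can prove that these are algebraic if $e=1$, or if $W$ is hyperbolic. The hypothesis forces $W$ to be hyperbolic. If $d\geq3$ and $W$ is anisotropic, we do not know how to construct the cycles, and so the analog of Theorem \ref{T:BMM} at arbitrary level remains open for $d\geq 3$.

\vskip 10pt
Our method is the theta correspondence for unitary groups over $D$, and its outline is that of \cite{BMM}. A class of low degree has a very non-tempered Arthur parameter. This produces a pole of the standard $L$-function, and the pole shows that the class is a theta series. We also borrow from \cite{BMM} the factorization of cocycles in the Fock model. The rationality of a Hodge class enters through Hodge-Tate theory, in the spirit of the work of Blasius and Rogawski on Picard surfaces \cite{BR}. It fixes the signature of $W$ at all real places, which allows us to break $W$ into small summands whose theta series are again Hodge classes.

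The regularized Siegel-Weil formula over $D$ is due to Yamana \cite{Y}. We need a closely related statement on residues of Eisenstein series, with control of $W$ at the inert places, and we prove it in Section \ref{S:poles}. From the trace formula we need only weak base change, as proved by Shin \cite{Sh}. Like the classification used in \cite{BMM}, it depends on the weighted fundamental lemma, whose remaining cases are proved in the preprint \cite{HD} of Halleck-Dub\'e.

\section{\bf Cohomology and Theta Classes}\label{S:theta}

In this section, we fix notation and construct the classes that will span the cohomology. Write $[G]=G(F)\backslash G(\A)$, let $\eta$ be the quadratic character of $E/F$, and let $\nu$ denote the reduced norm. Put
\[ H^j=\varinjlim_K H^j(X_K,\Q),\qquad \Hdg^k=\varinjlim_K\Hdg^k(X_K). \]
The group $G(\A_f)$ acts admissibly on $H^j$. It preserves the Hodge structure, the Hodge inner product and the canonical class $\kappa\in\Hdg^1$. Primitivity always refers to the ample class $\kappa$.

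At a real place, $V$ is Morita equivalent to a complex Hermitian space $V_+\oplus V_-$, where $V_-$ is a line at $v_0$ and is zero elsewhere. At $v_0$, let $K_0=U(V_+)\times U(V_-)$ and $\fp_+=V_+\otimes V_-^*$, with dual $\fp_-$. For $a+b\le p$, let $\Lambda_{a,b}\subset\bigwedge^a\fp_+\otimes\bigwedge^b\fp_-$ be the $K_0$-type of highest weight
\[ (1^a,\,0^{p-a-b},\,(-1)^b;\ b-a). \]
There is a unique cohomological unitary representation $J_{a,b}$ of $U(p,1)$ with lowest $K_0$-type $\Lambda_{a,b}$. It contains $\Lambda_{a,b}$ once. The highest weight of any of its $K_0$-types has, on $U(p)$, exactly $a$ positive and $b$ negative entries \cite{VZ}.

We call an irreducible $\pi\subset L^2([G])$ \emph{of type $(a,b)$} if $\pi_{v_0}\cong J_{a,b}$ and $\pi$ is trivial at the other real places. It gives a space $H(\pi)\cong\pi_f$ of primitive harmonic $(a,b)$-forms. By Matsushima's formula, the $H(\pi)$ are exactly the irreducible $G(\A_f)$-submodules of the semisimple module $H^{a,b}_{\prim}$.

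\vskip 10pt
Fix a nontrivial character $\psi$ of $F\backslash\A$ and a nonzero element of $E$ of trace zero. The latter turns Hermitian forms into skew-Hermitian ones. A \emph{datum} is a pair $(W,\chi)$, where $W$ is a nondegenerate Hermitian space of some rank $m$ over $D$, and $\chi$ is a unitary Hecke character of $E$ with $\chi|_{\A^\times}=\eta^{dm}$. The groups $G$ and $G'=U(W)$ form a dual pair. At a non-split place it is an ordinary unitary dual pair in $N$ and $dm$ variables, and at a split place it is of type II.

The character $\chi$ splits the metaplectic cover over $G(\A)$ by the doubling construction (see \cite{HKS,Y} and Section \ref{S:poles}). The choice of splitting over $G'$ will not matter. We obtain a Weil representation $\omega_{W,\chi}$, and each $\phi\in\omega_{W,\chi}$ gives a \emph{theta function} $\theta_\phi$ on $[G]$. As representations of $G(\A)$,
\[ \omega_{W\oplus W',\chi\chi'}=\omega_{W,\chi}\,\hat\otimes\,\omega_{W',\chi'},\qquad\text{and}\qquad\theta_{\phi\otimes\phi'}=\theta_\phi\,\theta_{\phi'}. \]

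At a real place $v$, write $\chi_v(z)=(z/|z|)^{t_v}$, and let $(r_v,s_v)$ be the signature of $W$, so that $r_v+s_v=dm$. By a \emph{Fock structure} on $W$ we mean a choice of Cartan involution of each $G'(F_v)$. It determines a dense subspace $\cP_v$ of the local Weil representation. We order $r_v$ and $s_v$ so that, as a representation of $U(V_+)\times U(V_-)$,
\begin{equation}\label{E:fock}
\cP_v=\Sym\big((V_+\oplus V_-^*)^{r_v}\oplus(V_+^*\oplus V_-)^{s_v}\big)\otimes{\det}_{V_+}^{(t_v+r_v-s_v)/2}\,{\det}_{V_-}^{(t_v-r_v+s_v)/2}.
\end{equation}

Call the datum \emph{cohomological} if $t_v=s_v-r_v$ for all real $v$. In this case $1\in\cP_v$ is $G(F_v)$-invariant for $v\neq v_0$. Put $(a,b)=(r_{v_0},s_{v_0})$. Then $\cP_{v_0}$ is the tensor product of $a$ Fock spaces of signature $(1,0)$ and $b$ of signature $(0,1)$. These contain $\fp_+$, respectively $\fp_-$, in degree one. The inclusions $\varphi_{1,0}$ and $\varphi_{0,1}$ are relative Lie algebra cocycles \cite[Part 1]{BMM}, and their exterior product is an injective cocycle
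\[ \varphi_{a,b}:\ {\textstyle\bigwedge^a}\fp_+\otimes{\textstyle\bigwedge^b}\fp_-\longrightarrow\cP_{v_0}. \]
For any finite Schwartz function $\phi_f$, the theta function of $\varphi_{a,b}\otimes1\otimes\phi_f$ is thus a closed $(a,b)$-form on some $X_K$. We denote the span of the resulting classes by
\[ \Th(W,\chi)\subset H^{a,b}. \]
If $W\oplus W'$ carries the sum of Fock structures on $W$ and $W'$, then by construction
\begin{equation}\label{E:product}
\Th(W\oplus W',\chi\chi')=\Th(W,\chi)\cdot\Th(W',\chi').
\end{equation}
We allow $W=0$, in which case $\Th(0,\chi)$ is a line in $H^0_\C$.

\section{\bf Hodge Types and Arthur Parameters}\label{S:parameters}

In this section, we determine the shape of the Arthur parameter of a class of low degree, and relate it to the Hodge types of the conjugates of the class.

Let $\pi$ be a representation of some type with $\pi_f^K\ne0$. Let $\tilde E\subset\C$ be the Galois closure of $E$. Let $\mathbb T$ be the spherical Hecke algebra of $G$, with $\Q$-coefficients, at the places above the large primes $q$ that split completely in $\tilde E$. It acts on $\pi_f^K$ by a character $\lambda$. Fix a prime $\ell$ and an isomorphism $\overline\Q_\ell\cong\C$. We use three known results.

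\vskip 5pt
\noindent (a) \emph{Weak base change} \cite[\S2.5]{Sh}. There is a conjugate self-dual isobaric representation
\[ \Pi=\boxplus_i\,\tau_i[h_i],\qquad \tau[h]=\tau|\cdot|^{(h-1)/2}\boxplus\dots\boxplus\tau|\cdot|^{(1-h)/2}, \]
of $GL_N(\A_E)$, with each $\tau_i$ unitary cuspidal, whose infinitesimal character and almost all of whose Satake parameters are the base changes of those of $\pi$. Each $\tau_i$ is conjugate self-dual. Indeed, by the purity lemma \cite[Lemme 4.9]{C1}, the conjugate dual of $\tau_i[h_i]$ is a summand with the same infinitesimal character, and the infinitesimal character of $\Pi$ is regular.

\vskip 5pt
\noindent (b) \emph{Galois representations} \cite{CH,C2}. The $\tau_i$ are tempered at almost all places. Attached to $\Pi|\cdot|^{-p/2}$ is an $\ell$-adic representation
\[ \rho=\bigoplus_i\bigoplus_{l=0}^{h_i-1}\rho_i(-l) \]
of the Galois group of $E$, where $\rho_i$ corresponds to $\tau_i|\cdot|^{(h_i-N)/2}$ and is pure of weight $N-h_i$. At every embedding of $E$, the Hodge-Tate weights of $\rho$ are $0,1,\dots,p$, each occurring once. (Here $\Q_\ell(-1)$ has Hodge-Tate weight $1$.) Let $\rho^{(j)}$ be the sum of the pieces of weight $j$.

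\vskip 5pt
\noindent (c) \emph{The congruence relation} \cite{We}. After shrinking $K$, the variety $X_K$ is $\mathbb T$-equivariantly open and closed in a PEL Shimura variety $\tilde X$ for the similitude group of $V$, defined over $\tilde E$. At a prime above $q$ this group is split, and Frobenius acting on the cohomology of $\tilde X$ is a root of the Hecke polynomial.

The representation of the dual group which defines this polynomial is the standard representation of one factor $GL_N$, or its dual, twisted by a character. That character corresponds to a central element, and the center acts on $\tilde X$ through a finite group. So there is an integer $w\geq1$, independent of $q$, with the following property. If $\alpha$ is an eigenvalue of Frobenius on
\[ M=H^j_{\text{\rm \'et}}(\tilde X_{\overline\Q},\overline\Q_\ell)[\lambda], \]
then $\alpha^w$ is an eigenvalue of $\rho(\mathrm{Frob})^w$. Depending on sign conventions, one may have to replace $\Pi$ by its dual here. This does not affect the following statement.

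\begin{Prop}\label{P:types}
Suppose that $\lambda$ occurs in $H^{a,b}(X_K)$, where $j=a+b$ satisfies $j+\max(a,b)\le p$. After renumbering the summands of $\Pi$, the following hold.
\vskip 5pt
\noindent (i) $\tau_1$ is a character $\chi$. Moreover $h_1\equiv N-j\pmod2$, and $h_1\geq N-j>h_i$ for $i>1$.
\vskip 5pt
\noindent (ii) The exponents $t_v$ of $\chi$ satisfy $|t_v|\le j$, and $\chi|_{\A^\times}=\eta^j$.
\vskip 5pt
\noindent (iii) Let $\sigma\in\operatorname{Aut}(\C)$, and let $v$ be the real place given by $\sigma^{-1}|_F$. If $\sigma\circ\lambda$ occurs in $H^{a',b'}(X_K)$ with $a'+b'=j$, then $|a'-b'|=|t_v|$.
\vskip 5pt
\noindent (iv) The partial $L$-function $L^S(s,\pi^\vee\times\chi)=L^S(s,\Pi^\vee\otimes\chi)$ has a pole at $s=(h_1+1)/2$.
\end{Prop}

\begin{proof}
By Deligne's theorem $M$ is pure of weight $j$, so we may replace $\rho$ by $\rho^{(j)}$ in (c). The condition in (c) says that the characteristic polynomial of $\rho^{(j)}(g^w)$, evaluated at $g^w|_M$, is nilpotent. This condition is Zariski closed. By the Chebotarev theorem, it holds on the Zariski closure of the image of the Galois group of $\tilde E$ in $GL(M)\times GL(\rho^{(j)})$. This closure contains the Hodge-Tate cocharacters \cite{Se}. Hence, at each embedding of $\tilde E$, every Hodge-Tate weight of $M$ is one of $\rho^{(j)}$.

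By \cite{Fa}, the Hodge-Tate weights of $M$ at the embedding $\sigma^{-1}$ are the jumps of the Hodge filtration on the $\lambda$-eigenspace of $H^j_{dR}(\tilde X/\tilde E)\otimes_{\sigma^{-1}}\C$. Applying $\sigma$, we see that they are the $a'$ for which $\sigma\circ\lambda$ occurs in $H^{a',j-a'}(\tilde X)$.

Take $\sigma=1$. Some piece of weight $j$, say $\rho_1(-l)$, has the Hodge-Tate weight $a$. Then $h_1=N-j+2l$, and the Tate twists of this piece account for the Hodge-Tate weights
\[ a-l,\ a-l+1,\ \dots,\ p-b+l. \]
What is left of $\{0,\dots,p\}$ consists of two intervals, of lengths $a-l$ and $b-l$. Both lengths are at most $\max(a,b)<N-j$. A second Hodge-Tate weight of $\rho_1$ would need $h_1$ consecutive integers in these intervals, which is impossible. Likewise $h_i<N-j$ for $i>1$. This proves (i).

It follows that $\rho^{(j)}$ is the character attached to $\chi|\cdot|^{-j/2}$. Its Hodge-Tate weights at the two embeddings above $v$ are $(j\pm t_v)/2$, which gives (iii). They are nonnegative integers, so $|t_v|\le j$ and $t_v\equiv j \pmod 2$. Since $\chi|_{\A^\times}$ is $1$ or $\eta$, we get (ii).

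At $s=(h_1+1)/2$, the summand $\chi[h_1]$ contributes $\zeta_E^S(1)\zeta_E^S(2)\cdots\zeta^S_E(h_1)$ to the $L$-function. The other summands contribute values of $L^S(s,\tau_i^\vee\otimes\chi)$ at points $s\geq1+(h_1-h_i)/2>1$, where the Euler product converges absolutely. This proves (iv).
\end{proof}

\section{\bf Poles and Theta Functions}\label{S:poles}

The goal of this section is the following proposition.

\begin{Prop}\label{P:pole}
Let $\pi\subset L^2([G])$ be irreducible, let $1\le h<N$, and let $\chi$ be a unitary Hecke character of $E$ with $\chi|_{\A^\times}=\eta^{N-h}$. Suppose that $L^S(s,\pi^\vee\times\chi)$ has a pole at $s=(h+1)/2$.
\vskip 5pt
\noindent (i) One has $N-h=dm$ for an integer $m$. There is a space $W$ of rank $m$ such that $\pi$ is not orthogonal to the theta functions of $(W,\chi)$.
\vskip 5pt
\noindent (ii) If $N-h$ is even, $W$ can be chosen to be hyperbolic at all finite inert places where $\pi$ and $\chi$ are unramified.
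\end{Prop}

For $d=1$, part (i) is proved in \cite{BMM}, following Kudla-Rallis \cite{KR} and Ichino \cite{I}. We compare Fourier coefficients as in \cite{KR}, using ideas of Howe \cite{H1} and Li \cite{Li} on singular forms. A cutoff will spare us both the regularization of theta integrals and the structure of the degenerate principal series at the bad places.

\vskip 10pt
Let $\bG=U(V\oplus-V)$, and let $P$ be the stabilizer of the diagonal. Its Levi factor consists of elements $m(a)$ with $a\in GL_n(D)$. Its unipotent radical is the space $\Her_n$ of Hermitian matrices over $D$, which we identify with its dual by $\psi$ and the reduced trace. Let $I(s)$ be the representation of $\bG(\A)$ unitarily induced from $(\chi|\cdot|^s)\circ\nu$, and let $E(g,\Phi_s)$ be the Eisenstein series. We use smooth sections at the real places, as we may by \cite{La}. The poles of $E(g,\Phi_s)$ with $s>0$ are at most simple \cite{Y}. Thus the residue is a continuous equivariant map from $I(h/2)$ onto a space $\cR$ of smooth automorphic forms.

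For a datum $(W,\chi)$ of rank $m$, the Weil representation $\omega$ of $\bG(\A)\times G'(\A)$ is realized on $\mathcal S(W_\A^n)$. The group $G'$ acts linearly, $y\in\Her_n$ acts by multiplication by $\psi(\operatorname{Trd}\,yQ(x))$, where $Q(x)$ is the Gram matrix, and
\[ \omega(m(a))\phi(x)=\mu(a)\phi(xa),\qquad\mu=(\chi|\cdot|^{dm/2})\circ\nu. \]
On $G\times1$, this is the tensor product of $\omega_{W,\chi}$ with a space carrying the trivial action. Hence the theta kernel
\[ \Theta_\phi(g,g')=\sum_{x\in W^n}\omega(g)\phi(g'^{-1}x), \]
for fixed $g'$, restricts on $G\times1$ to a theta function of $(W,\chi)$.

\vskip 5pt
Let $v$ be a finite place at which $D$ is split, so that $\bG_v$ is $U(N,N)$ or $GL_{2N}$. For a Hermitian space $W_v$ of dimension $N-h$ over $E_v$, let $R(W_v)$ be the space of $U(W_v)$-coinvariants of the Weil representation. We use the following result of Kudla and Sweet \cite{KS}:
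\begin{equation}\label{E:KS}
\begin{gathered}
\text{the $R(W_v)$ are irreducible and are distinct constituents of $I_v(h/2)$,}\\
\text{and every proper quotient of $I_v(h/2)$ is a sum of some of them.}
\end{gathered}
\end{equation}
By the \emph{reduced rank} of a matrix over $D$ or $D_v$ we mean its rank over a splitting field. It is clear from the model that $R(W_v)$ has no $\psi_T$-equivariant functional if $T$ has reduced rank $>N-h$. If $T$ has reduced rank $N-h$, then $Q^{-1}(T)$ is empty or is one free orbit of $U(W_v)$, and the $\psi_T$-equivariant functionals are the multiples of the integral over it.

Choose a finite set $S$ of places, containing the real ones and a finite one, with the following properties for $v\notin S$. The algebra $D_v$ is split, $\chi_v$ is unramified, and $\pi_v$ has a vector fixed by a hyperspecial subgroup. This subgroup is the stabilizer of a lattice which is self-dual up to scaling; let $\mathbf K_v\subset\bG_v$ be the stabilizer of the doubled lattice. Finally, for some $W^0_v$ there is a $\mathbf K_v$-fixed Schwartz function $\phi_v^0$ with nonzero image in $R(W_v^0)$. By \eqref{E:KS}, no other $R(W_v)$ has a $\mathbf K_v$-fixed vector.

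If $N-h$ is even and $v$ is inert, the last condition holds with $W^0_v$ hyperbolic, because a hyperbolic space contains self-dual lattices for every scaling of its form. In this case we choose $S$ to contain none of the places in Proposition \ref{P:pole}(ii).

\begin{Lem}\label{L:doubling}
There are $f\in\pi$ and $\Phi\in I(h/2)^{\mathbf K^S}$ such that the residue $\cF$ attached to $\Phi$ satisfies $\int_{[G]}\cF((g,1))\overline{f(g)}\,dg\ne0$.
\end{Lem}

\begin{proof}
As $V$ is anisotropic, $G(F)\times1$ acts simply transitively on $P(F)\backslash\bG(F)$. For data spherical outside $S$, the unramified doubling integral \cite{LR} therefore gives
\[ \int_{[G]}E((g,1),\Phi_s)\overline{f(g)}\,dg=\frac{L^S(s+\frac12,\pi^\vee\times\chi)}{\Delta^S(s)}\int_{G(F_S)}\Phi_{s}((g,1))\overline{f(g)}\,dg, \]
where $\Delta^S(s)=\prod_{i=1}^NL^S(2s+i,\eta^{h+i})$ is finite and nonzero for $s>0$. The group $G(F_S)$ is open in $P(F_S)\backslash\bG(F_S)$. So we can take the restriction of $\Phi_s$ to it to be a test function independent of $s$, and make the last integral a nonzero constant. The pole of the $L$-function persists for our choice of $S$, since local $L$-factors have no zeros and $S$ may be taken inside any larger admissible set; if $S$ has to be enlarged, the factors removed are recovered by using spherical sections there.
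\end{proof}

For a Schwartz function $\beta$ on $\Her_n$ over a finite product of completions, write $\beta*\cF$ for its action by right translation. The Fourier coefficients along $\Her_n$ satisfy
\begin{equation}\label{E:conv}
(\beta*\cF)_T(m(a))=\hat\beta(a^*Ta)\,\cF_T(m(a)).
\end{equation}
By weak approximation on $P\backslash\bG$, the set $\bG(F)P(\A)$ is dense in $\bG(\A)$. So \eqref{E:conv} gives Howe's principle: for a finite place $v$ and an integer $r$, all coefficients of reduced rank $\geq r$ vanish on $\cR$ if and only if $\cR$ is killed by every $\beta$ on $\Her_n(F_v)$ with $\hat\beta$ supported in reduced rank $\geq r$.

\begin{Lem}\label{L:rank}
The largest reduced rank of a nonzero Fourier coefficient on $\cR$ is $N-h$. In particular $N-h=dm$ with $1\le m<n$. At a finite place where $D$ is split, $\cR$ is a sum of copies of the $R(W_v)$.
\end{Lem}

\begin{proof}
For nondegenerate $T$, the coefficient $E_T$ is a product of local Jacquet integrals. These are entire \cite{Ka,Wa}, and almost all of them are the local factors of $\Delta^S(s)^{-1}$. Hence the nondegenerate coefficients vanish on $\cR$, and $\cR$ is killed by all $\beta$ at $v$ with $\hat\beta$ supported on invertible matrices. This fails for $I_v(h/2)$, as one sees from sections supported in the big cell. So $\cR$ is a sum of proper quotients of $I_v(h/2)$, and \eqref{E:KS} gives the last assertion. The first now follows from Howe's principle, since $\cR\neq0$ by Lemma \ref{L:doubling}. The reduced rank of a matrix over $D$ is divisible by $d$.
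\end{proof}

By a \emph{cutoff} we mean a Schwartz function $\beta$ on $\Her_n(F_S)$ such that $\hat\beta$ has compact support, consisting of matrices of reduced rank $\geq dm$ at every place of $S$.

\begin{Lem}\label{L:generate}
The $\bG(F_S)$-translates of the vectors $\beta*\Phi$, with $\beta$ a cutoff, span a dense subspace of $I_S(h/2)$.
\end{Lem}

\begin{proof}
Let $J$ be the annihilator of these translates in the contragredient, which is induced from $(\chi^{-1}|\cdot|^{-h/2})\circ\nu$. It is a submodule killed by all cutoffs, and we must show that $J=0$.

Let $\bG_m\subset\bG$ be the unitary group of the first $m$ hyperbolic planes, with Siegel unipotent radical $\Her_m\subset\Her_n$ and long Weyl element $w_m$. Let $\beta_0$ be a Schwartz function on $\Her_m(F_S)$ with $\hat\beta_0$ compactly supported on the invertible matrices. If $\hat\gamma\in C_c^\infty(\Her_n(F_S))$, then $\beta_0*\gamma$ is a cutoff. Letting $\gamma$ run through an approximate identity, we find that $\beta_0$ kills $J$.

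An element $\Phi\in J$ transforms under $m(a)$ by a character of absolute value $|\nu(a)|^{(N-h)/2}=|\nu(a)|^{dm/2}$. So its restriction to $\bG_m$ is unitarily induced from a unitary character, and $y\mapsto\Phi(w_my)$ lies in $L^2(\Her_m(F_S))$. The Fourier transform of this function vanishes on the invertible matrices, whose complement has measure zero. Hence $\Phi$ vanishes on the big cell of $\bG_m$, and $\Phi(1)=0$. As $J$ is a submodule, $J=0$.
\end{proof}

\begin{Lem}\label{L:theta}
Let $\cF=\beta*\cF'$, where $\beta$ is a cutoff and $\cF'\in\cR^{\mathbf K^S}$. Then
\[ \cF(g)=\sum_W\int_{[G']}\Theta_{\phi_W}(g,g')\,dg' \]
for suitable Schwartz functions $\phi_W$. The sum runs over the finitely many spaces $W$ of rank $m$ which are Morita equivalent to $W^0_v$ at all $v\notin S$. The integrands are bounded, locally uniformly in $g$.
\end{Lem}

\begin{proof}
For $W$ of rank $m$, let $\Omega\subset W^n=\operatorname{Hom}(D^n,W)$ be the set of surjections. It is one orbit of $GL_n(D)$, and $G'$ acts freely on it. Every $T\in\Her_n(F)$ of reduced rank $dm$ equals $Q(x)$ for a unique $W$ and a unique $x\in G'(F)\backslash\Omega(F)$. Fix $W$ and $x_0\in\Omega(F)$, and let $T=Q(x_0)$.

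The stabilizer $M_T$ of $T$ in $GL_n(D)$ is an extension of $G'\times GL_{n-m}(D)$ by a vector group. The function
\[ c(a)=\mu(a)^{-1}\cF_T(m(a)) \]
is left invariant under $M_T(F)$. By Lemma \ref{L:rank} and the description of the functionals on $R(W_v)$, it is also left invariant under $M_T(F_v)$ for all $v\notin S$. Since $M_T$ is a rational variety (by the Cayley transform), $M_T(F)$ is dense in $M_T(F_S)$. So $c$ is left invariant under $M_T(\A)$. In other words, it is a $G'(\A)$-invariant function of $x=x_0a$.

For $v\notin S$, a nonzero $\mathbf K_v$-fixed vector of $\cR$ generates a copy of $R(W_v^0)$. Thus $c=0$ unless $W$ is as in the statement, and in that case
\[ c(x)=c_S(x_S)\prod_{v\notin S}\int_{G'(F_v)}\phi^0_v(g'^{-1}x_v)\,dg' \]
for a smooth $G'(F_S)$-invariant function $c_S$ on $\Omega(F_S)$. The map $Q$ identifies $G'(F_S)\backslash\Omega(F_S)$ with an open and closed set of matrices of reduced rank $dm$. By \eqref{E:conv}, $c_S$ has compact support on this quotient. Hence it is the $G'(F_S)$-average of some $\phi_S\in C_c^\infty(\Omega(F_S))$. Put $\phi_W=\phi_S\otimes\bigotimes_{v\notin S}\phi^0_v$.

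We now bound the integrand. Let $u\in S$ be a finite place. Every point of $\bG(\A)$ has a neighborhood $\gamma p_0C$, where $\gamma\in\bG(F)$, $p_0\in P(\A)$, and $C$ is a compact set whose components at $u$ fix $\phi_W$. For $g\in p_0C$, the functions $\omega(g)\phi_W$ form a bounded family, supported where $x_u\in\Omega(F_u)$. So only $x\in\Omega(F)$ contribute to $\Theta_{\phi_W}(g,g')$.

Write such an $x$ as a matrix in a Witt basis of $W$; all of its rows are nonzero. On a Siegel set of $G'$, the element $g'^{-1}$ acts, up to a compact set, by scaling the rows by positive numbers. These lie in $[t^{-1},t]$, where $t$ is the largest of them. The sum over the row scaled by $t$ is $O(t^{-A})$ for every $A$, and the sums over the other rows grow at most polynomially in $t$. This gives the bound.

Both sides of the asserted identity are therefore continuous functions on $\bG(F)\backslash\bG(\A)$. On $P(\A)$, the right side unfolds to the sum of the Fourier coefficients of $\cF$ of reduced rank $dm$. The other coefficients of $\cF$ vanish on $P(\A)$, by Lemma \ref{L:rank} and \eqref{E:conv}. The identity follows by density.
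\end{proof}

\begin{proof}[Proof of Proposition \ref{P:pole}]
The integral in Lemma \ref{L:doubling} is a nonzero continuous functional on $I_S(h/2)$. By Lemma \ref{L:generate}, it is nonzero on a translate of some $\beta*\Phi$. By Lemma \ref{L:theta} and Fubini's theorem, $f$ is not orthogonal to the restriction to $G\times 1$ of some $\Theta_\phi(\cdot,g')$, with $W$ as in that lemma. This proves (i), and (ii) follows from the choice of $S$.
\end{proof}

\section{\bf Theta Classes in Low Degree}\label{S:span}

We can now show that theta classes detect all the primitive cohomology in our range.

\begin{Thm}\label{T:span}
Let $\pi$ be of type $(a,b)$, with $j=a+b\geq1$ and $j+\max(a,b)\le p$. Let $\chi$ be the character of Proposition \ref{P:types}. Then $d$ divides $j$, and there is a space $W$ of rank $j/d$ such that:
\vskip 5pt
\noindent (i) the datum $(W,\chi)$ is cohomological, of signature $(a,b)$ at $v_0$;
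\vskip 5pt
\noindent (ii) for every Fock structure on $W$, the space $\Th(W,\chi)$ is not orthogonal to $H(\pi)$.
\vskip 5pt
\noindent If $j$ is even, $W$ can be chosen to be hyperbolic at all finite inert places where $\pi$ and $\chi$ are unramified.
\end{Thm}

\begin{proof}
We have $h_1<N$. Otherwise $\pi_v$ would be a character at some split place, and $\pi$ would be a character by strong approximation, contrary to $j\geq1$. Propositions \ref{P:types} and \ref{P:pole} now give a space $W$ with $dm=N-h_1\le j$, satisfying the last assertion, such that the map
\[ A:\omega_{W,\chi}\longrightarrow\pi,\qquad\phi\mapsto\text{the orthogonal projection of $\theta_\phi$}, \]
is nonzero. Fix any Fock structure. Then $\pi_v$ is a quotient of $\cP_v$ at each real place.

\vskip 5pt
(i) A highest weight for $U(V_+)$ in $\Sym(V_+^{r}\oplus V_+^{*s})$ has at most $r$ positive and at most $s$ negative entries. By \eqref{E:fock}, every highest weight for $U(V_+)$ in $\cP_v$ thus has the entry
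\[ z_v=(t_v+r_v-s_v)/2 \]
in the positions $r_v+1,\dots,\dim V_+-s_v$. This range is nonempty, since $r_v+s_v\le j<p$. For $v\neq v_0$, the trivial representation occurs, so $z_v=0$.

At $v_0$, which we drop from the notation, $\Lambda_{a,b}$ occurs, so $z\in\{0,\pm1\}$. If $z=1$, then $p-s\le a$, and hence $s\geq p-a\geq j$. This forces $(r,s)=(0,j)$ and $t=j+2$, contradicting Proposition \ref{P:types}(ii). The case $z=-1$ is symmetric. Hence $z=0$, and so $r\geq a$ and $s\geq b$. As $r+s\le j$, we get $(r,s)=(a,b)$ and $dm=j$.

\vskip 5pt
(ii) Since $z=0$, a $K_0$-type of $J_{a,b}$ can occur in $\cP_{v_0}$ only in degrees $\geq j$. In degree $j$, the type $\Lambda_{a,b}$ can occur only in $\Sym^a(V_+\otimes\C^a)\otimes\Sym^b(V_+^*\otimes\C^b)$, and by the Cauchy formula it occurs there exactly once. Thus $\Lambda_{a,b}$ is a $K_0$-type of minimal degree in $J_{a,b}$, and its space of joint harmonics is $\varphi_{a,b}(\Lambda_{a,b})$. At the other real places, the joint harmonics of the trivial type are the constants.

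Put $\cH=\varphi_{a,b}(\Lambda_{a,b})\otimes1$, and let $\mathfrak g'$ be the complexified Lie algebra of $G'(F_\infty)$. By Howe's theorem \cite[Lemma 4.1]{H2}, an equivariant map from $\bigotimes_{v|\infty}\cP_v$ to a multiple of $\pi_\infty$ is zero as soon as it kills $U(\mathfrak g')\cH$.

Suppose that $\Th(W,\chi)$ is orthogonal to $H(\pi)$. This says that $A(\cH\otimes\phi_f)=0$ for all $\phi_f$. The map $A$ is $G'(F)$-invariant, so $A(g'\cH\otimes\phi_f)=0$ for all $\phi_f$ and all $g'$ in the image of $G'(F)$ in $G'(F_\infty)$. This image is dense, so the same holds for all $g'\in G'(F_\infty)$. Differentiating and applying Howe's theorem, we get $A=0$, a contradiction.
\end{proof}

\vskip 5pt
\noindent{\bf Remark:} In particular, $H^{a,b}_\prim=0$ in this range unless $d$ divides $a+b$, and $H^1=0$ if $d\geq2$. Vanishing theorems of this kind go back to Rapoport-Zink and Clozel; see \cite{C3}.

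\section{\bf Products of Hodge Classes}\label{S:products}

In this section, we prove Theorems \ref{T:main} and \ref{T:ring}. Call $W$ \emph{elementary} if it has signature $(e,e)$ at every real place. Its rank is then $2e/d$, which is $1$ or $2$, and $(W,1)$ is a cohomological datum.

\begin{Lem}\label{L:hodge}
If $W$ is elementary and $3e\le p$, then $\Th(W,1)\subset\Hdg^e\otimes\C$.
\end{Lem}

\begin{proof}
Let $\lambda$ be a character of $\mathbb T$ occurring in $\Th(W,1)^K\subset H^{e,e}(X_K)$. Taking harmonic projections, we find a representation $\pi$ of some type, with eigencharacter $\lambda$, which is not orthogonal to the theta functions of $(W,1)$. Proposition \ref{P:types} applies with $a=b=e$, and gives a character $\chi$.

At almost every split place, $\pi_v$ occurs in the Weil representation of $GL_N\times GL_{2e}$. By the type II correspondence \cite{M}, its Satake parameter contains that of the trivial representation of $GL_{N-2e}$. In particular, it has the eigenvalue $q_v^{(N-2e-1)/2}$. The $\tau_i$ are tempered and $h_i<N-2e$ for $i>1$, so this eigenvalue comes from $\chi[h_1]$. Hence $\chi$ is trivial at almost all split places, and so $\chi=1$.

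By Proposition \ref{P:types}(iii), every conjugate of $\lambda$ occurs in $H^{2e}(X_K)$ only in type $(e,e)$. The sum of the eigenspaces of these conjugates is defined over $\Q$, so it is spanned by Hodge classes.
\end{proof}

\begin{Lem}\label{L:split}
If $r_v,s_v\geq eu$ at every real place, then $W=W_1\oplus\dots\oplus W_u\oplus W'$ with each $W_i$ elementary.
\end{Lem}

\begin{proof}
Suppose that $u\geq1$. The $(2e/d)$-tuples in $W\otimes_\Q\mathbb R$ whose Gram matrix has signature $(e,e)$ at every real place form a nonempty open set. A rational point of this set spans an elementary subspace $W_1$. Now apply induction to $W_1^\perp$.
\end{proof}

Let $\cU^{j,c}$ be the largest sub-Hodge structure of $H^j$ of coniveau $\geq c$. It is stable under $G(\A_f)$, and $\cU^{2k,k}=\Hdg^k$. For $j\le p$, the Lefschetz decomposition gives
\begin{equation}\label{E:lef}
\cU^{j,c}=\cU^{j,c}_\prim\oplus\kappa\cdot\cU^{j-2,c-1}.
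\end{equation}

\begin{Prop}\label{P:products}
Let $c\geq1$, $j\geq2c$ and $2j-c\le p$, and put $u=\lfloor c/e\rfloor$. If $H(\pi)\subset\cU^{j,c}_{\prim}\otimes\C$, then Theorem \ref{T:span} applies to $\pi$, and any space $W$ it provides has $r_v,s_v\geq c$ for all real $v$. Moreover, $H(\pi)$ is not orthogonal to $(\Hdg^e)^u\cdot H^{j-2eu}$.
\end{Prop}

\begin{proof}
The type $(a,b)$ of $\pi$ satisfies $j+\max(a,b)\le2j-c\le p$, so the theorem applies. Since $\cU^{j,c}$ is defined over $\Q$, every conjugate of the eigencharacter of $\pi$ occurs in it, and hence in some type $(a',b')$ with $a',b'\geq c$. By Proposition \ref{P:types}(iii), $|t_v|\le j-2c$ for \emph{every} real place $v$. As $r_v+s_v=j$ and $s_v-r_v=t_v$, this means that $r_v,s_v\geq c$.

Decompose $W$ as in Lemma \ref{L:split}, and choose a Fock structure compatible with the decomposition. By \eqref{E:product},
\[ \Th(W,\chi)=\Th(W_1,1)\cdots\Th(W_u,1)\cdot\Th(W',\chi). \]
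If $u\geq1$, then $3e\le3c\le p$, and Lemma \ref{L:hodge} applies to the first $u$ factors. We conclude by Theorem \ref{T:span}(ii).
\end{proof}

We shall apply this through a simple observation. Let $\cD\subset\cU^{j,c}$ be a $G(\A_f)$-stable sub-Hodge structure which is not orthogonal to any $H(\pi)\subset\cU_\prim^{j,c}\otimes\C$ with $\pi_f^K\neq0$. The vectors of $\cU^{j,c}_\prim\otimes\C$ orthogonal to $\cD$ form a sum of spaces $H(\pi)$, so none of them is $K$-fixed and nonzero. Hence $\cD^K$ projects onto the primitive part of $(\cU^{j,c})^K$, and \eqref{E:lef} gives
\begin{equation}\label{E:step}
(\cU^{j,c})^K=\cD^K+\kappa\cdot(\cU^{j-2,c-1})^K.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:ring}]
We use induction on $k$, the case $k=0$ being trivial. If $e$ does not divide $k$, then $d$ does not divide $2k$, and $\Hdg^k_\prim=0$ by Theorem \ref{T:span}. If $e$ divides $k$, apply Proposition \ref{P:products} with $(j,c)=(2k,k)$. It shows that \eqref{E:step} holds at every level for $\cD=(\Hdg^e)^{k/e}$. In both cases the assertion in the direct limit follows from that for $k-1$. Since $\Hdg^k(X_K)$ is finite dimensional, a single $K'$ suffices.
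\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Here $e=1$. We may assume that $c\geq1$ and $j\geq2c$. The space $\cD=(\Hdg^1)^c\cdot H^{j-2c}$ is a $G(\A_f)$-stable sub-Hodge structure of coniveau $\geq c$. By Proposition \ref{P:products}, \eqref{E:step} and induction on $c$,
\[ \cU^{j,c}=(\Hdg^1)^c\cdot H^{j-2c}. \]
By the Lefschetz $(1,1)$ theorem, a product of $c$ elements of $\Hdg^1$ is the class of an algebraic cycle of codimension $c$. So a class in $(\cU^{j,c})^K$ is supported in codimension $c$ after pullback to some $X_{K'}$. Pushing forward along the finite \'etale map $X_{K'}\to X_K$ proves (ii). The case $(j,c)=(2k,k)$ is (i) in codimension $k$. Codimension $p-k$ follows, since multiplication by $\kappa^{p-2k}$ maps $\Hdg^k(X_K)$ onto $\Hdg^{p-k}(X_K)$.
\end{proof}

\section{\bf Division Algebras of Odd Degree}\label{S:odd}

It remains to prove Theorem \ref{T:odd}. Let $\mathbb H_E$ be the hyperbolic plane over $E$, so that $\mathbb H=\mathbb H_E\otimes_ED$ is the hyperbolic plane over $D$. We give $\mathbb H$ a Fock structure induced from one on $\mathbb H_E$.

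\begin{Lem}\label{L:KM}
The space $\Th(\mathbb H,1)\subset H^{d,d}$ lies in the complex span of the algebraic classes.
\end{Lem}

\begin{proof}
Let $V_E$ be $V$ viewed as a Hermitian space over $E$ by means of the reduced trace. It has signature $(pd,d)$ at $v_0$ and is definite at the other real places. For small $K$, the inclusion $G\subset U(V_E)$ gives a morphism from $X_K$ to a smooth quasi-projective Shimura variety $Y$ for $U(V_E)$. The symplectic spaces $V\otimes_D\mathbb H$ and $V_E\otimes_E\mathbb H_E$ coincide, and both groups act linearly on $\mathcal S(V_\A)$. So $\omega_{\mathbb H,1}$ is the restriction of the Weil representation of $U(V_E)$ for its dual pair with $U(\mathbb H_E)$.

In the Fock model, the Kudla-Millson form of $U(pd,d)$ is, up to a scalar,
\[ \bigwedge_{i=1}^{d}\Big(\sum_{\alpha=1}^{pd}z'_\alpha\,\xi_{\alpha i}\Big)\wedge\Big(\sum_{\alpha=1}^{pd}z''_\alpha\,\overline{\xi}_{\alpha i}\Big). \]
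Here $z'_\alpha,z''_\alpha$ are the positive Fock variables, and the $\xi_{\alpha i}$ are the standard cotangent vectors \cite[Part 1]{BMM}. The group $U(p,1)$ is embedded diagonally in $d$ blocks, and $\xi_{\alpha i}$ restricts to zero unless $\alpha$ lies in the $i$-th block. Hence this form restricts to a nonzero multiple of $\varphi_{d,d}$.

So $\Th(\mathbb H,1)$ is spanned by pullbacks of classes of Kudla-Millson theta series on the varieties $Y$. By the main theorem of \cite{KM}, such a class is a linear combination of classes of special cycles and of the top Chern class of the tautological bundle on the components of $Y$. These classes are algebraic, and so are their pullbacks.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:odd}]
Let $k\geq1$, and let $H(\pi)\subset\Hdg^k_\prim\otimes\C$ with $\pi_f^K\neq0$. Take $(W,\chi)$ as in Theorem \ref{T:span}, including its last assertion. By Proposition \ref{P:products}, $W$ has signature $(k,k)$ at every real place. Since $d$ is odd, the rank $2k/d$ of $W$ is even. We claim that $W$ is hyperbolic.

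Let $v$ be a non-split finite place at which $K$ contains a hyperspecial subgroup, so that $v$ is inert. The representation $\pi_v$ is a quotient of the local Weil representation. Over $E_v$, the Witt index of $W$ is at most $k$, and that of $V$ is $\lfloor N/2\rfloor>k$. Consider Kudla's filtration \cite{K} of the Jacquet module of the Weil representation along the stabilizer of a maximal isotropic subspace of $V_v$. Because of this inequality, each graded piece is induced from a representation in which some $GL_i(E_v)$, with $i\geq1$, acts by an unramified twist of $\chi_v\circ\det$. But the Jacquet module of $\pi_v$ is nonzero and has unramified cuspidal support. Hence $\chi_v$ is unramified, and $W_v$ is hyperbolic.

The ratio of the discriminants of $W$ and $\mathbb H^{k/d}$ is therefore a local norm from $E$ at all places but possibly one. By the product formula and the Hasse norm theorem, it is a global norm. Hermitian spaces over $D$ are classified by rank, discriminant and signatures \cite[Ch.~10, \S6]{Sc}. So $W\cong\mathbb H^{k/d}$, as claimed.

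By \eqref{E:product} and Lemma \ref{L:KM}, $\Th(W,\chi)=\Th(\mathbb H,1)^{k/d}\cdot\Th(0,\chi)$ lies in the span of the algebraic classes, and by Theorem \ref{T:span} it is not orthogonal to $H(\pi)$. Thus \eqref{E:step} applies to the space $\cD\subset\Hdg^k$ of algebraic classes, and gives
\[ \Hdg^k(X_K)=\cD^K+\kappa\cdot\Hdg^{k-1}(X_K). \]
By pushforward, $\cD^K$ consists of algebraic classes on $X_K$. The theorem follows by induction on $k$ and the hard Lefschetz theorem.
\end{proof}

\end{document}
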